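\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thmm}{Theorem}[section]
\newtheorem{corr}[thmm]{Corollary}
\newtheorem{propp}[thmm]{Proposition}
\theoremstyle{definition}
\newtheorem{exee}[thmm]{Example}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\newtheorem*{term}{Terminology}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Relative Property (T) for modules over non-amenable groups}
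\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a countable group $\Gamma$ acts on some infinite abelian group $A$ in such a way that $(\Gamma\ltimes A,A)$ has relative Property~(T) if and only if $\Gamma$ is not amenable. The group $A$ can be chosen free abelian and the action faithful. Moreover, a single module serves for all non-amenable subgroups of $\Gamma$ at once, as $\Z^2$ does for $\SL_2(\Z)$, and every countable $\Gamma$-module embeds in such a module. The characterization does not extend to totally disconnected locally compact groups acting on discrete modules.
\end{abstract}

\maketitle

\section{Introduction}

A pair $(G,A)$, where $A$ is a subgroup of a group $G$, has \emph{relative Property~(T)} if every unitary representation of $G$ with almost invariant vectors has a nonzero $A$-invariant vector. The basic example, which goes back to Kazhdan \cite{Kaz} and Margulis \cite{Mar}, is $(\SL_2(\Z)\ltimes\Z^2,\Z^2)$. Burger \cite{Bur} sharpened it as follows: if $H$ is any subgroup of $\SL_2(\Z)$, then $(H\ltimes\Z^2,\Z^2)$ has relative Property~(T) exactly when $H$ is not amenable.

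Pairs $(\Gamma\ltimes A,A)$ with $A$ abelian became central objects with the work of Popa \cite{Pop} on rigid inclusions of von Neumann algebras, and this led to the following problem.

\smallskip
\emph{Which countable groups $\Gamma$ act on an infinite abelian group $A$ so that $(\Gamma\ltimes A,A)$ has relative Property~(T)?}
\smallskip

An amenable group has no such action. Valette \cite{Val} constructed actions for many arithmetic lattices. Fern\'os \cite{Fer} then settled the case of finite rank: a finitely generated group has such an action on an abelian group of nonzero finite $\Q$-rank if and only if it has a homomorphism to some $\SL_n(\R)$ whose image has non-amenable Zariski closure. In infinite rank, the main examples are the pairs $(\EL_2(R)\ltimes R^2,R^2)$ for finitely generated rings $R$, due to Shalom \cite{Sha} in the commutative case and to Kassabov \cite{Kas} in general. Ioana \cite{Ioa} and Cornulier and Tessera \cite{CT} gave necessary and sufficient conditions on a given module, in terms of measures on its dual.

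The constructions just mentioned start from a suitable realization of $\Gamma$ by matrices. We show that nothing of the kind is needed, and that Burger's theorem has an analogue for every countable group. Write $\Z^{(\N)}$ for the free abelian group of countably infinite rank.

\begin{thmm}[see Corollary \ref{cor:burger}]\label{thm:intro1}
Every countable group $\Gamma$ has a faithful action on $A=\Z^{(\N)}$ such that, for every subgroup $H\subset\Gamma$, the pair $(H\ltimes A,A)$ has relative Property~(T) if and only if $H$ is not amenable.
\end{thmm}

In particular, amenability is the only obstruction in the problem above.

\begin{corr}[see subsection \ref{subs:cons}]\label{cor:intro_char}
For a countable group $\Gamma$ and a prime $p$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is not amenable.
\item $\Gamma$ acts faithfully on $A=\Z^{(\N)}$ so that $(\Gamma\ltimes A,A)$ has relative Property~(T).
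\item The same holds with $A=(\Z/p\Z)^{(\N)}$.
\item There are a countable group $G$ and an infinite amenable normal subgroup $N$ such that $G/N\simeq\Gamma$ and $(G,N)$ has relative Property~(T).
\item There are a countable group $G$ without the Haagerup Property and a normal subgroup $N$ with the Haagerup Property such that $G/N\simeq\Gamma$.
\end{enumerate}
\end{corr}

\begin{exee}
Corollary \ref{cor:intro_char} applies to non-amenable finitely generated groups that are torsion or simple. Such a group acts on a torsion-free abelian group of finite rank through a finite quotient, so infinite rank cannot be avoided in (2).
\end{exee}

Theorem \ref{thm:intro1} is a special case of an embedding theorem, which is our main result.

\begin{thmm}[Theorem \ref{thm:main}]\label{thm:intro2}
Let $\Gamma$ be a countable group and $M$ a countable $\Gamma$-module. Then $M$ is a submodule of a countable $\Gamma$-module $A$ such that $A/M$ is a free abelian group and $(H\ltimes A,A)$ has relative Property~(T) for every non-amenable subgroup $H\subset\Gamma$.
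\end{thmm}

The proof works equally well for non-split extensions. Here is one consequence.

\begin{corr}[see Corollary \ref{cor:ext}]
Let $\Gamma$ be an infinite discrete group with Property~(T). Every countable extension of $\Gamma$ with abelian kernel embeds in an extension of $\Gamma$ with abelian kernel that has Property~(T).
\end{corr}

The argument has three steps. In Section \ref{sec:crit} we fix a finite symmetric family $S$ in $\Gamma$, and call a set of characters of $A$ \emph{thick} if each of its elements has at least a quarter of its $S$-translates in the set. An almost invariant probability measure concentrated near $0$ gives most of its mass to a thick set near $0$. It is therefore enough to build a module in which a small neighbourhood of $0$ contains no thick set with a nonzero element.

In Section \ref{sec:codes} we construct linear relations between two finite families of elements of a module. They force a character that is small on a quarter of the $S$-translates of the first family to be twice as small on the second. The second family is one element longer than the first. So we can iterate, and use the spare place to reach, one at a time, all the generators of the module.

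This imposes far more relations than there are generators. In Section \ref{sec:module} we check that the module nevertheless does not collapse, because each relation involves so many translates that a combination of relations always has large support. This is where non-amenability is used.

Several ingredients of Section \ref{sec:codes} come from elsewhere. That non-amenability allows a free module to embed in one of smaller rank is due, over a field, to Bartholdi and Kielak \cite{BK}. We need a quantitative version with prescribed supports, and obtain it by the counting argument used for the graph codes of Tanner \cite{Tan} and Sipser and Spielman \cite{SS}. Recovery from a fraction of the translates is Shamir's secret sharing \cite{Sham}. To perform it over $\Z$ we use Lenstra's exceptional units \cite{Len}, as Desmedt and Frankel did \cite{DF}.

Section \ref{sec:cons} contains the proofs of the corollaries. It also shows that the discreteness of $\Gamma$ matters.

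\begin{propp}[Proposition \ref{prop:tree}]
Let $G$ be the automorphism group of a regular tree of finite valency at least $3$, acting continuously on a countable discrete abelian group $A$. If $(G\ltimes A,A)$ has relative Property~(T), then $A$ is finite.
\end{propp}

\section{A criterion for relative Property (T)}\label{sec:crit}

\begin{term}
Except in subsection \ref{subs:tree}, all groups under study are discrete. A $\Gamma$-\emph{module} is a left $\Z\Gamma$-module. If $Y$ is an abelian group, $Y[\Gamma]=\Z\Gamma\otimes_\Z Y$ denotes the $\Gamma$-module of finite sums $\sum_g g\cdot y_g$ with $y_g\in Y$. The \emph{support} of such a sum is $\{g\mid y_g\neq0\}$. We identify $Y$ with $1\cdot Y$. Tensor products are over $\Z$, and $\N$ contains $0$.

For $x\in\R/\Z$, we write $|x|$ for the distance from $x$ to $0$. The dual of an abelian group $A$ is $\widehat A=\Hom(A,\R/\Z)$. If $A$ is a $\Gamma$-module, then $\Gamma$ acts on $\widehat A$ on the right, by $(\chi g)(a)=\chi(ga)$.

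A \emph{symmetric family} in $\Gamma$ is a nonempty finite family $S=(s_1,\dots,s_d)$, repetitions allowed, for which there is an involution $i\mapsto i'$ of the indices with $s_{i'}=s_i^{-1}$.
\end{term}

\subsection{Thick sets of characters}

\begin{defn}
Let $A$ be a $\Gamma$-module and $S=(s_1,\dots,s_d)$ a symmetric family in $\Gamma$. A subset $\Omega\subset\widehat A$ is \emph{$S$-thick} if, for every $\chi\in\Omega$, there are at least $d/4$ indices $i$ such that $\chi s_i\in\Omega$.
\end{defn}

As in \cite{Bur,Sha}, the proof of the following criterion is an analysis of the spectral measure of an almost invariant vector.

\begin{prop}\label{prop:crit}
Let $G$ be a countable group and $A$ an abelian normal subgroup, viewed as a $G/A$-module. Let $S$ be a symmetric family in $G/A$, let $B\subset A$ be finite, and let $\delta>0$. Suppose that every $S$-thick subset of
$$\Omega_0=\{\chi\in\widehat A\mid\ |\chi(b)|\le\delta\ \text{ for all }b\in B\}$$
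is contained in $\{0\}$. Then $(G,A)$ has relative Property~(T).
\end{prop}

\begin{proof}
Define a decreasing sequence of closed subsets of $\widehat A$ by
$$\Omega_{n+1}=\{\chi\in\Omega_n\mid \chi s_i\in\Omega_n\text{ for at least $d/4$ indices }i\},$$
and let $\Omega_\infty$ be their intersection. If $\chi\in\Omega_\infty$, the sets $\{i\mid\chi s_i\in\Omega_n\}$ decrease with $n$ and have at least $d/4$ elements, hence so does their intersection. Thus $\Omega_\infty$ is $S$-thick, and $\Omega_\infty=\{0\}$.

Let $L(\chi)\in\N\cup\{\infty\}$ be the number of $n\in\N$ such that $\chi\in\Omega_n$. Set
$$D_i=\{\chi\mid L(\chi s_i)<L(\chi)\},\qquad U_i=\{\chi\mid L(\chi s_i)>L(\chi)\},$$
so that $D_is_i=U_{i'}$, and consider the function
$$u=\frac1d\sum_{i=1}^d(1_{D_i}-1_{U_i}).$$
If $\chi\in\Omega_n\smallsetminus\Omega_{n+1}$, then more than $3d/4$ of the $\chi s_i$ lie outside $\Omega_n$, and so have a smaller value of $L$. Hence $u\ge1/2$ on $\Omega_0\smallsetminus\{0\}$. Also $u(0)=0$, and $u\ge-1$ everywhere.

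Now let $\pi$ be a unitary representation of $G$. Let $\xi$ be a unit vector that is moved by at most $\eps$ by every $b\in B$ and by some lift $\tilde s_i\in G$ of every $s_i$. Let $\mathsf P$ be the projection-valued measure on $\widehat A$ associated with $\pi|_A$, and set $\mu=\langle\mathsf P(\cdot)\xi,\xi\rangle$. For every Borel set $\Omega$, we have $\mathsf P(\Omega s_i)=\pi(\tilde s_i)^{-1}\mathsf P(\Omega)\pi(\tilde s_i)$, so $|\mu(\Omega s_i)-\mu(\Omega)|\le2\eps$. Therefore
$$\tfrac12\,\mu(\Omega_0\smallsetminus\{0\})-\mu(\widehat A\smallsetminus\Omega_0)\le\int u\,d\mu=\frac1d\sum_i\bigl(\mu(D_i)-\mu(D_is_i)\bigr)\le2\eps.$$
On the other hand, $|e^{2\pi ix}-1|\ge4|x|$ on $\R/\Z$. So, for $b\in B$,
$$16\delta^2\,\mu(\{\chi\mid\ |\chi(b)|>\delta\})\le\|\pi(b)\xi-\xi\|^2\le\eps^2.$$
Combining the two estimates gives
$$\|\mathsf P(\{0\})\xi\|^2=\mu(\{0\})\ge1-4\eps-\frac{3|B|\eps^2}{16\delta^2}.$$
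This is positive for small $\eps$, and $\mathsf P(\{0\})\xi$ is $A$-invariant.
\end{proof}

\section{Codes over non-amenable groups}\label{sec:codes}

In this section, $\Gamma$ is a countable group and $H$ is a non-amenable subgroup.

\subsection{Preliminaries}

\begin{lem}\label{lem:ring}
For every $n$, there exist a nonzero commutative ring $O$, whose additive group is free of finite rank, and $n$ elements of $O$ whose pairwise differences are units.
\end{lem}

\begin{proof}
Let $q\ge n$ be a prime, $\zeta$ a primitive $q$-th root of unity, and $O=\Z[\zeta]$. Consider the elements $(1-\zeta^i)/(1-\zeta)$ for $0\le i<q$. The difference of two of them has the form $\zeta^j(1-\zeta^l)/(1-\zeta)$, where $q$ does not divide $l$. This is a unit, because $\zeta$ is a power of $\zeta^l$.
\end{proof}

The Vandermonde matrix of any $m$ of these elements, say $x_1,\dots,x_m$, is invertible over $O$. Hence the following holds for every $O$-module $V$.
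\begin{itemize}
\item[(V1)] Evaluation at $x_1,\dots,x_m$ is a bijection from the polynomials of degree $<m$ with coefficients in $V$ onto $V^m$.
\item[(V2)] If $c_1,\dots,c_m\in V$ and $\sum_ix_i^lc_i=0$ for all $0\le l<m$, then all the $c_i$ vanish.
\end{itemize}

\begin{lem}\label{lem:kesten}
There exist an integer $k\ge1$ and a symmetric family $S=(s_1,\dots,s_d)$ in $H$, with $d=64k$, such that $\|\sum_i\rho(s_i)\|\le2k$, where $\rho$ is the right regular representation of $\Gamma$.
\end{lem}

\begin{proof}
Some finite symmetric set $\Sigma\subset H$ generates a non-amenable subgroup, and the restriction of $\rho$ to this subgroup is a multiple of its regular representation. By Kesten's theorem \cite{Kes}, the operator $|\Sigma|^{-1}\sum_{s\in\Sigma}\rho(s)$ has norm $<1$. Choose $l$ so that its $l$-th power has norm at most $1/32$. Set $k=|\Sigma|^l$, and let $S$ consist of the products of all $l$-tuples of elements of $\Sigma$, each repeated $64$ times.
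\end{proof}

\subsection{An expanding homomorphism}

Fix $k$ and $S$ as in Lemma \ref{lem:kesten}. By Lemma \ref{lem:ring}, choose a ring $O$ with $d+2k+2$ elements
$$\theta_1,\dots,\theta_d,\ \eta_1,\dots,\eta_{2k+2}$$
whose pairwise differences are units. Let $P$ be the group of polynomials of degree $<56k$ with coefficients in $O$, and let $Y=O^k$. Both are free abelian groups of finite rank. Set $\ell_i=(1,\theta_i,\dots,\theta_i^{k-1})\in Y$, and define a homomorphism of $\Gamma$-modules
$$\alpha:P[\Gamma]\to Y[\Gamma],\qquad \alpha(g\cdot f)=\sum_{i=1}^dgs_i\cdot f(\theta_i)\ell_i.$$
For an abelian group $N$, the induced map $(P\otimes N)[\Gamma]\to(Y\otimes N)[\Gamma]$ is again denoted by $\alpha$.

\begin{lem}\label{lem:exp}
For every abelian group $N$ and every $\xi\in(P\otimes N)[\Gamma]$,
$$|\supp\alpha(\xi)|\ge4\,|\supp\xi|.$$
\end{lem}

\begin{proof}
Write $\xi=\sum_gg\cdot f_g$, where each $f_g$ is a polynomial of degree $<56k$ with coefficients in the $O$-module $O\otimes N$. Let $E=\supp\xi$. Call a pair $(g,i)$ \emph{active} if $f_g(\theta_i)\neq0$, and call $gs_i$ its \emph{endpoint}. By (V1), a nonzero $f_g$ vanishes at fewer than $56k$ of the $64k$ points $\theta_i$. So there are at least $8k|E|$ active pairs.

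For $w\in\Gamma$, let $n(w)$ be the number of active pairs with endpoint $w$. Then $n(w)\le\sum_i1_E(ws_i^{-1})$, so $\sum_wn(w)^2\le4k^2|E|$ by Lemma \ref{lem:kesten}. It follows that
$$\sum_{w:\ n(w)>k}n(w)\le\frac1k\sum_wn(w)^2\le4k|E|.$$
Thus at least $4k|E|$ active pairs have an endpoint $w$ with $n(w)\le k$. Accordingly, there are at least $4|E|$ elements $w$ with $1\le n(w)\le k$.

The coefficient of $\alpha(\xi)$ at such an element $w$ is $\sum_if_{ws_i^{-1}}(\theta_i)\ell_i$. Between $1$ and $k$ of the values $f_{ws_i^{-1}}(\theta_i)$ are nonzero, so this coefficient is nonzero by (V2).
\end{proof}

\subsection{Contraction of characters}

Fix a $\Z$-basis $B$ of $Y$, and let $B^+=B\cup\{(0,1)\}$ be the corresponding basis of $Y\oplus\Z$.

\begin{lem}\label{lem:contr}
There exist $\delta>0$ and a homomorphism $\beta:P\to Y\oplus\Z$ with the following property. Let $\chi$ be a character of $Y[\Gamma]$ and $\chi'$ a character of $Y\oplus\Z$ such that
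$$\chi(\alpha(f))=\chi'(\beta(f))\qquad\text{for all }f\in P.$$
Let $0<\tau\le\delta$, and suppose that, for at least $d/4$ indices $i$, we have $|\chi(s_i\cdot b)|\le\tau$ for all $b\in B$. Then $|\chi'(c)|\le\tau/2$ for all $c\in B^+$.
\end{lem}

\begin{proof}
Choose a surjective additive map $p:O^{k+1}\to Y\oplus\Z$, and set
$$\beta_1(f)=p\bigl(f(\eta_1),\dots,f(\eta_{k+1})\bigr),\qquad \beta_2(f)=p\bigl(f(\eta_{k+2}),\dots,f(\eta_{2k+2})\bigr).$$
Let $I$ be a set of at least $d/4=16k$ indices. The points $\theta_i$ with $i\notin I$, together with all the $\eta_j$, number at most $50k+2\le56k$. By (V1), the values of an element of $P$ at these points can be prescribed. So, for each $c\in B^+$, we can choose $f_{I,c},f'_{I,c}\in P$ vanishing at $\theta_i$ for all $i\notin I$, and such that
$$(\beta_1,\beta_2)(f_{I,c})=(c,0),\qquad(\beta_1,\beta_2)(f'_{I,c})=(0,c).$$
Each of $\alpha(f_{I,c})$ and $\alpha(f'_{I,c})$ is a sum of elements $\pm s_i\cdot b$ with $i\in I$ and $b\in B$. There are finitely many pairs $(I,c)$; let $C\ge1$ be an integer bounding the number of terms in all these sums. Define
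$$\beta=\beta_1+2C\beta_2,\qquad\delta=\frac1{8C^2}.$$

Now let $\chi,\chi',\tau$ be as in the statement, and let $I$ be the set of indices given by the hypothesis. Since $\beta(f_{I,c})=c$ and $\beta(f'_{I,c})=2Cc$, we obtain
$$|\chi'(c)|\le C\tau,\qquad|2C\chi'(c)|\le C\tau.$$
By the first inequality, $\chi'(c)$ is represented by a real number $x\in[-C\tau,C\tau]$. Then $2Cx\in[-1/4,1/4]$, so that $|2C\chi'(c)|=2C|\chi'(c)|$. The second inequality now gives $|\chi'(c)|\le\tau/2$.
\end{proof}

\section{Construction of the module}\label{sec:module}

\subsection{The presentation}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a countable group and $M$ a countable $\Gamma$-module. There exists a countable $\Gamma$-module $A$, containing $M$ as a submodule, with the following properties.
\begin{itemize}
\item[(1)] The abelian group $A/M$ is free.
\item[(2)] If $H\subset\Gamma$ is a non-amenable subgroup and $1\to A\to G\to H\to1$ is any extension inducing the given action of $H$ on $A$, then $(G,A)$ has relative Property~(T).
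\end{itemize}
\end{thm}

If $\Gamma$ is amenable, take $A=M$. Otherwise, list the finitely generated non-amenable subgroups of $\Gamma$ as $(H_j)_{j\in\N}$, with repetitions if necessary. Every non-amenable subgroup contains some $H_j$. Applied to $H_j$, Section \ref{sec:codes} provides data
$$S_j,\quad P_j,\quad Y_j,\quad B_j,\quad\alpha_j,\quad\beta_j,\quad\delta_j.$$
Define $\Gamma$-modules
$$F=\bigoplus_{(j,n)\in\N^2}Y_j[\Gamma],\qquad R=\bigoplus_{(j,n)\in\N^2}P_j[\Gamma].$$
If $x$ belongs to $Y_j[\Gamma]$ or $P_j[\Gamma]$, we denote by $x^{j,n}$ its copy in the summand indexed by $(j,n)$. The countable set
$$T=\{(g\cdot b)^{j,n}\mid (j,n)\in\N^2,\ g\in\Gamma,\ b\in B_j\}\cup M$$
generates $F\oplus M$ as an abelian group. Choose a sequence $(t_n)_{n\in\N}$ in $T$ in which every element of $T$ occurs infinitely often, and set
$$\iota_{j,n}:Y_j\oplus\Z\to F\oplus M,\qquad\iota_{j,n}(y,m)=y^{j,n+1}+mt_n.$$
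Let $r:R\to F\oplus M$ be the homomorphism of $\Gamma$-modules determined by
\begin{equation}\label{eq:rel}
r(f^{j,n})=\alpha_j(f)^{j,n}-\iota_{j,n}(\beta_j(f))\qquad(f\in P_j).
\end{equation}
Our module is
$$A=(F\oplus M)/r(R).$$

\subsection{The underlying abelian group}

Let $\bar r:R\to F$ be the composite of $r$ with the projection to $F$. Call the elements of $\N^2\times\Gamma$ \emph{cells}. If $N$ is an abelian group, an element of $F\otimes N$ (resp.\ $R\otimes N$) is a finitely supported function on cells, whose value at $(j,n,g)$ lies in $Y_j\otimes N$ (resp.\ $P_j\otimes N$). In this subsection, supports are sets of cells.

\begin{lem}\label{lem:supp}
For every abelian group $N$ and every $\xi\in R\otimes N$,
$$|\supp\bar r(\xi)|\ge2\,|\supp\xi|.$$
\end{lem}

\begin{proof}
Write $\bar r=r_1-r_2$, according to the two terms in (\ref{eq:rel}). The map $r_1$ is a direct sum of copies of the maps $\alpha_j$. So $|\supp r_1(\xi)|\ge4|\supp\xi|$ by Lemma \ref{lem:exp}.

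If $\xi$ is supported on a single cell $(j,n,g)$, then $r_2(\xi)$ is supported on at most two cells: $(j,n+1,g)$ and, when $t_n\notin M$, the cell supporting $gt_n$. Hence $|\supp r_2(\xi)|\le2|\supp\xi|$ for all $\xi$. The lemma follows.
\end{proof}

In particular, $\bar r$ is injective, so $r(R)\cap M=\{0\}$. Thus $M$ embeds in $A$, and $A/M=F/\bar r(R)$.

We use Pontryagin's criterion \cite[Theorem 19.1]{Fuc}: a countable torsion-free abelian group is free if all its subgroups of finite rank are free.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $E$ be a finite set of cells, and let $F_E$ be the finitely generated group of elements of $F$ supported in $E$. Consider the torsion abelian group
$$W=\{\xi\in R\otimes\Q/\Z\mid\supp\bar r(\xi)\subset E\},$$
and let $\Xi$ be the union of the supports of its elements.

We claim that $|\Xi|\le|E|$. Let $W'$ be a finite subgroup of $W$. Evaluation at a cell is a homomorphism, so a cell that lies in the support of some element of $W'$ lies in the support of at least half of them. Each of these supports has at most $|E|/2$ cells, by Lemma \ref{lem:supp}. Averaging over $W'$, we see that their union has at most $|E|$ cells. The claim follows, because $W$ is the directed union of its finite subgroups.

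So there is a finite set of cells $E'\supset E$ such that $\bar r$ maps all elements of $R$ supported in $\Xi$ into $F_{E'}$. If $E$ is empty, we can take $E'$ empty.

Suppose now that $a\in F$ and $m\ge1$ satisfy $ma=x+\bar r(\xi)$, with $x\in F_E$ and $\xi\in R$. Then $\xi\otimes\frac1m\in W$, so the values of $\xi$ outside $\Xi$ are divisible by $m$. Write $\xi=\xi_0+m\xi_1$, with $\xi_0$ supported in $\Xi$. Then
$$m\,(a-\bar r(\xi_1))=x+\bar r(\xi_0)\in F_{E'},$$
whence $a-\bar r(\xi_1)\in F_{E'}$.

We have shown that an element of $A/M$ having a positive multiple in the image of $F_E$ lies in the image of $F_{E'}$. Taking $E$ empty, we see that $A/M$ is torsion-free. Given a subgroup of finite rank, choose $E$ so that the image of $F_E$ contains a maximal independent subset of it. The subgroup is then contained in the image of $F_{E'}$, so it is finitely generated, hence free. By Pontryagin's criterion, $A/M$ is free.
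\end{proof}

\subsection{Relative Property (T)}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Choose $j$ with $H_j\subset H$. We identify $\widehat A$ with the group of characters of $F\oplus M$ that vanish on $r(R)$. Let $\Omega$ be an $S_j$-thick subset of
$$\{\chi\in\widehat A\mid\ |\chi(b^{j,0})|\le\delta_j\ \text{ for all }b\in B_j\}.$$
In view of Proposition \ref{prop:crit}, it suffices to show that $\Omega\subset\{0\}$.

We prove by induction on $n$ that
\begin{equation}\label{eq:ind}
|\chi(b^{j,n})|\le2^{-n}\delta_j\qquad\text{for all }\chi\in\Omega\text{ and }b\in B_j.
\end{equation}
This holds for $n=0$. Assume it for $n$, and let $\chi\in\Omega$. For at least a quarter of the members $s$ of the family $S_j$, the character $\chi s$ lies in $\Omega$, and hence
$$|\chi((s\cdot b)^{j,n})|=|(\chi s)(b^{j,n})|\le2^{-n}\delta_j\qquad\text{for all }b\in B_j.$$
By (\ref{eq:rel}), Lemma \ref{lem:contr} applies to the restriction of $\chi$ to the summand of $F$ indexed by $(j,n)$, and to $\chi'=\chi\circ\iota_{j,n}$. It yields (\ref{eq:ind}) for $n+1$, and also
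$$|\chi(t_n)|\le2^{-n-1}\delta_j.$$
So this last inequality holds for all $n$ and all $\chi\in\Omega$. Each $t\in T$ equals $t_n$ for infinitely many $n$, and therefore $\chi(t)=0$. Since $T$ generates $F\oplus M$, we conclude that $\chi=0$.
\end{proof}

\section{Consequences and limitations}\label{sec:cons}

\subsection{Amenability and extensions}\label{subs:cons}

We shall use two standard facts \cite{BHV}. First, relative Property~(T) passes to homomorphic images of pairs. Second, an infinite subgroup of an amenable discrete group never has relative Property~(T), as the regular representation shows.

\begin{cor}\label{cor:burger}
Let $\Gamma$ be a countable group, and let $A$ be either $\Z^{(\N)}$ or $(\Z/p\Z)^{(\N)}$, with $p$ prime. There is a faithful action of $\Gamma$ on $A$ such that, for every subgroup $H\subset\Gamma$, the pair $(H\ltimes A,A)$ has relative Property~(T) if and only if $H$ is not amenable.
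\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to the free $\Gamma$-module $M$ of countably infinite rank, and call the resulting module $A_0$. Since $A_0/M$ is free abelian, $M$ is a direct summand of $A_0$ as an abelian group. So $A_0\simeq\Z^{(\N)}$, and $A_0/pA_0\simeq(\Z/p\Z)^{(\N)}$ contains $M/pM$. The actions on $M$ and $M/pM$ are faithful, hence so are those on $A_0$ and $A_0/pA_0$. The rest follows from Theorem \ref{thm:main}(2) and the two facts above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro_char}]
By Corollary \ref{cor:burger}, (1) implies (2) and (3). Each of these clearly implies (4). Each also implies (5), since abelian groups have the Haagerup Property, while a group having an infinite subgroup with relative Property~(T) does not.

Suppose that $\Gamma$ is amenable. Then the group $G$ in (4) would be amenable, so (4) fails. So does (5), because the Haagerup Property passes from $N$ to $G$ when $G/N$ is amenable \cite[\S6.1]{CCJJV}.
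\end{proof}

\begin{cor}\label{cor:ext}
Let $G_0$ be a countable group and $M$ an abelian normal subgroup such that $\Gamma=G_0/M$ is not amenable. Then $G_0$ is a subgroup of a countable group $G$ having an abelian normal subgroup $A$ such that
$$G=AG_0,\qquad A\cap G_0=M,$$
and $(G,A)$ has relative Property~(T). If $\Gamma$ has Property~(T), then so does $G$.
\end{cor}

\begin{proof}
Let $A\supset M$ be given by Theorem \ref{thm:main}. The elements $(m,-m)$, for $m\in M$, form a normal subgroup of $G_0\ltimes A$ that meets both factors trivially. Let $G$ be the quotient. It is an extension of $\Gamma$ with kernel $A$, to which Theorem \ref{thm:main}(2) applies. Finally, relative Property~(T) for $(G,A)$ and Property~(T) for $G/A$ together imply Property~(T) for $G$.
\end{proof}

\begin{rem}
Let $\Gamma$ be any infinite discrete group with Property~(T). Taking for $M$ a trivial module, we see that every countable abelian group is contained in the centre of a group with Property~(T) of the form $\Gamma\ltimes A$, with $A$ abelian.
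\end{rem}

Our construction uses infinitely many relations, even for a single subgroup $H_j$. We leave the following question open.

\begin{que}
For which finitely presented groups $\Gamma$ is there an infinite, finitely presented $\Gamma$-module $A$ such that $(\Gamma\ltimes A,A)$ has relative Property~(T)?
\end{que}

\subsection{Automorphism groups of trees}\label{subs:tree}

\begin{prop}\label{prop:tree}
Let $\mathcal T$ be a regular tree of finite valency at least $3$, and let $G=\Aut(\mathcal T)$ act continuously on a countable discrete abelian group $A$. If $(G\ltimes A,A)$ has relative Property~(T), then $A$ is finite.
\end{prop}

\begin{proof}
For an oriented edge $e$, let $\mathcal T_e$ be the half-tree into which $e$ points. Let $G_{(e)}$ be the group of automorphisms fixing every vertex outside $\mathcal T_e$, and let $X_e\subset\widehat A$ be the annihilator of the subgroup of $G_{(e)}$-fixed elements. The compact groups $X_e$ are permuted transitively by $G$.

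Suppose first that they are trivial. Then all the groups $G_{(e)}$ act trivially on $A$. They generate a subgroup of index $2$ in $G$ \cite{Tit}. So $G\ltimes A$ has an amenable discrete quotient into which $A$ injects, and $A$ is finite.

Suppose now that the $X_e$ are nontrivial. We show that relative Property~(T) fails. Fix a vertex $o$ and $0<\eps<1$. Remove each unoriented edge with probability $\eps$, and choose a Haar-distributed element $\chi_e\in X_e$ for each oriented edge $e$, all choices being independent. This defines a compact $G$-space $Z$ with an invariant probability measure. If $C$ is a connected component of the remaining forest, set
$$\chi_C=\sum_{e\text{ leaving }C}\chi_e.$$
To see that this makes sense, let $a\in A$. There is a finite subtree $\mathcal T(a)$, containing $o$, whose pointwise stabilizer fixes $a$. Then $\chi_e(a)=0$ unless $\mathcal T_e$ meets $\mathcal T(a)$. The half-trees $\mathcal T_e$, for $e$ leaving $C$, are disjoint from each other and from $C$. So the sum defining $\chi_C(a)$ has finitely many nonzero terms, and it vanishes if $\mathcal T(a)\subset C$.

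Consider the space of pairs $(z,C)$, where $z\in Z$ and $C$ is a component of the forest defined by $z$. Give it the $G$-invariant measure obtained by integrating counting measure over $Z$. On its $L^2$-space, let $G$ act by translations, and let $a\in A$ act as multiplication by $e^{2\pi i\chi_C(a)}$. This is a unitary representation $\pi_\eps$ of $G\ltimes A$. It is continuous, since the functions $\varphi(z)1_{\{v\in C\}}$, with $\varphi\in L^2(Z)$ and $v$ a vertex, form a total set, and vertex stabilizers are open.

The unit vector $\xi=1_{\{o\in C\}}$ satisfies
$$\langle\pi_\eps(g)\xi,\xi\rangle=(1-\eps)^{\operatorname{dist}(o,go)},\qquad\|\pi_\eps(a)\xi-\xi\|^2\le4\eps\,|\mathcal T(a)|$$
for $g\in G$ and $a\in A$. The squared norm of its projection to the $A$-invariant vectors is the probability that $\chi_C=0$, where $C$ is the component of $o$. Almost surely, some edge $e$ leaves this component. Conditioning on the forest and on all the characters other than $\chi_e$, we see that this probability is at most $1/2$.

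Let $\pi'_\eps$ be the subrepresentation orthogonal to the $A$-invariant vectors. The component of $\xi$ in $\pi'_\eps$ has norm at least $1/\sqrt2$. It follows that $\bigoplus_{n\ge2}\pi'_{1/n}$ has almost invariant vectors, but no nonzero $A$-invariant vector.
\end{proof}

\end{document}
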